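# Moments and non-vanishing of Dedekind zeta functions of cubic fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the mean square of $\zeta_K(s)/\zeta(s)$ on the critical line, over cubic fields $K$ of discriminant at most $X$, is bounded by a power of $\log X$. We deduce an asymptotic formula with a power saving for the first moment at the central point, which answers a question of Shankar, Södergren and Templier. It follows that $\gg X/(\log X)^{O(1)}$ non-Galois cubic fields have $\zeta_K(1/2)<0$. All results are unconditional.

## 1. Introduction

For an étale cubic $\mathbb Q$-algebra $K$ of discriminant $D_K$, put
$$L_K(w)=\zeta_K(w)/\zeta(w)=\sum_n\lambda_K(n)n^{-w}.$$
Let $\mathcal F(X)$ be the set of isomorphism classes of cubic fields with $|D_K|\le X$. A *finite set of local specifications* $\Sigma$ gives, at each place $v$, a nonempty set $\Sigma_v$ of étale cubic $\mathbb Q_v$-algebras, and imposes no restriction at almost all $v$. Let $\mathcal F_\Sigma(X)\subset\mathcal F(X)$ be the corresponding subfamily.

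### Previous results

Shankar, Södergren and Templier [SST] asked for an asymptotic formula for $\sum_{K\in\mathcal F_\Sigma(X)}L_K(1/2)$. For a smoothed sum, with one prime required to be inert, they proved the upper bound $O(X^{29/28})$. They also proved a formula whose remainder involves further central values.

From this they deduced that at least $X^{64/95-o(1)}$ fields in $\mathcal F_\Sigma(X)$ have $\zeta_K(1/2)<0$. Their exponent is $2/(3-4\varpi)$ whenever $L_K(1/2)\ll|D_K|^{1/4-\varpi+\varepsilon}$. It therefore reaches $1$ only under the Lindelöf hypothesis, which gives $X^{1-\varepsilon}$ fields. Ahlquist [A] recently proved 75% non-vanishing under GRH.

For the second moment, I know of no earlier bound better than $X^{3/2-2\varpi+\varepsilon}$, which comes from summing the pointwise estimate.

### New results

**Theorem 1.** There is an absolute constant $A$ such that, for all $X\ge3$ and $t\in\mathbb R$,
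$$\sum_{K\in\mathcal F(X)}|L_K(\tfrac12+it)|^2\ll X\big((2+|t|)\log X\big)^A .$$

**Theorem 2.** There is an absolute constant $\delta>0$ such that, for every finite set of local specifications $\Sigma$,
$$\sum_{K\in\mathcal F_\Sigma(X)}L_K(\tfrac12)=c_\Sigma X\log X+c'_\Sigma X+O_\Sigma(X^{1-\delta}).$$
The constant $c_\Sigma>0$ is given in (5.4).

**Corollary 3.** For large $X$, the number of non-Galois $K\in\mathcal F_\Sigma(X)$ with $\zeta_K(1/2)<0$ is $\gg_\Sigma X/(\log X)^{A-2}$.

I do not optimize $A$ or $\delta$. The expected order of the second moment at $t=0$ is $X(\log X)^3$. Neither this order nor a positive proportion of non-vanishing is proved here.

### Method and credit

The starting point is the principle of Taniguchi and Thorne [TT2]: to compute the Fourier transform of an invariant function, write it as an average of indicators of subspaces and pass to annihilators. For binary cubic forms, it shows that the transform of "number of roots minus one" is supported on cubes of linear forms.

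Ohno–Nakagawa reflection, in O'Dorney's local form [O], turns the cube condition back into the original weight. This step is a discriminant-reducing identity of the kind found in [O]. Ahlquist [A] also observed that $\lambda_K$ reappears on the dual side, and estimated it using GRH.

We use the resulting self-duality to bound the second moment in terms of itself. Embedding each field many times in a longer family of orders then makes this inequality a contraction. This adapts the inflation arguments of Heath-Brown [HB] and Li [L] for quadratic characters.

**Notation.** The letter $C$ denotes absolute constants, which may change from line to line. We write $\tau$ for the divisor function, $\omega(n)$ for the number of prime factors, and $\widetilde W$ for the Mellin transform of $W$. The symbol $\sum^\flat$ denotes a sum over squarefree integers prime to $6$.

## 2. Quoted results

We use the functional equation, the convexity bound and the approximate functional equation of $L_K$ [IK, Ch. 5]. For a field $K$, the function $L_K$ is entire, with conductor $|D_K|$ and root number $1$. Its gamma factor $\gamma$ depends only on the sign of $D_K$. We also use $\#\mathcal F(X)=X/(3\zeta(3))+O(X^{5/6})$ [BST], and the fact that only $O(X^{1/2})$ of these fields are cyclic [C].

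**(F1) Cubic rings** [BST, §§2–3]. Cubic rings $R$ over $\mathbb Z$ or $\mathbb Z_p$ correspond to $\mathrm{GL}_2$-orbits on the space $\mathcal V$ of forms $f=ax^3+bx^2y+cxy^2+dy^3$. The correspondence preserves discriminants and automorphism groups. Let $\nu_p(R)$ be the number of zeros of $f$ in $\mathbb P^1(\mathbb F_p)$.

- Subrings of index $p$ correspond to these zeros. The zero $(1:0)$ gives the form $f(x,py)/p$.
- The ring $\mathbb Z+pR$ has form $pf$, and has $\nu_p(R)$ overrings of index $p$.
- If $R$ is nonmaximal at $p$ and $p\nmid f$, then $R$ has exactly one overring of index $p$.

For squarefree $n$, put
$$\lambda_n(R)=\prod_{p\mid n}(\nu_p(R)-1).$$
If $R$ is an order in $K$ that is maximal at $p$, then $\lambda_p(R)=\lambda_K(p)$.

**(F2) Counting orders** [DW, Thm. 6.1]. For an étale cubic $\mathbb Q_p$-algebra $E$ with local zeta factor $\zeta_E$,
$$\sum_{R\subset\mathcal O_E}[\mathcal O_E:R]^{-u}=\frac{\zeta_E(u)}{\zeta_E(2u)}(1-p^{-2u})^{-1}(1-p^{1-3u})^{-1}.$$

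**(F3) Shintani zeta functions** (Shintani, F. Sato, Datskovsky–Wright; see [TT1, §§4, 8]). Let $\Phi=\prod_p\Phi_p$ be a $\mathrm{GL}_2(\mathbb Z/m)$-invariant function on $\mathcal V(\mathbb Z/m)$. Let $\xi(s,\Phi)$ be the column vector with entries
$$\xi^\pm(s,\Phi)=\sum_{\pm\operatorname{disc}R>0}\frac{\Phi(R)}{|\operatorname{Aut}R|}\,|\operatorname{disc}R|^{-s}.$$

The dual lattice $\mathcal V^*$ consists of the forms with $3\mid b,c$, under the pairing $[f,f']=da'-cb'/3+bc'/3-ad'$. Define $\xi^*$ in the same way on $\mathcal V^*$, with $|\operatorname{disc}|/27$ in place of $|\operatorname{disc}|$. Put
$$\widehat\Phi(f')=m^{-4}\sum_f\Phi(f)e^{2\pi i[f,f']/m}.$$

Then $(s-1)(s-\frac56)\xi(s,\Phi)$ is entire, of finite order in vertical strips, and
$$\xi(1-s,\Phi)=m^{4s}\,\mathbf M(s)\,\xi^*(s,\widehat\Phi),$$
where
$$\mathbf M(s)=\frac{3^{3s-2}}{2\pi^{4s}}\Gamma(s)^2\Gamma(s-\tfrac16)\Gamma(s+\tfrac16)\begin{pmatrix}\sin2\pi s&\sin\pi s\\3\sin\pi s&\sin2\pi s\end{pmatrix}.$$

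The residue of $\xi^\pm$ at $5/6$ is a constant, depending only on the sign, times $\prod_p\int\Phi_p\,d\mu_p$. Here $\mu_p$ is the probability measure on $\mathcal V(\mathbb Z_p)$ proportional to $|a|_p^{-2/3}df$.

**(F4) Densities** [BST, §§4–5]. The $\Phi$-weighted number of orders in cubic fields with $0<\pm\operatorname{disc}\le X$ is
$$\alpha^\pm X\prod_p\int\Phi_p\,df+o(X),\qquad \alpha^+=\pi^2/72,\quad\alpha^-=\pi^2/24 .$$
The weights $1/|\operatorname{Aut}R|$ do not affect this formula.

Let $v(E)$ be the Haar measure of the set of forms over $\mathbb Z_p$ whose ring is $\mathcal O_E$. The total $v$-masses of the splitting types $(111),(12),(3),(1^21),(1^3)$ are, respectively,
$$(1-p^{-1})(1-p^{-2})\cdot\left(\tfrac16,\ \tfrac12,\ \tfrac13,\ p^{-1},\ p^{-2}\right).$$

**(F5) Reflection** (O'Dorney [O]). For an integer $D\ne0$, let $M_D$ be $\mathbb Z/3$ with Galois action through the character of $\mathbb Q(\sqrt D)$. Its Tate dual is $M_{-27D}$. For $k=\mathbb Q$ or $\mathbb Q_p$, a class $\alpha\in H^1(k,M_D)$ defines an étale cubic algebra of discriminant $D$ modulo squares. This algebra is a field exactly when $\alpha\ne0$.

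For $k=\mathbb Q_p$, let $g_{D,p}(\alpha)$ count its orders of discriminant $D$, up to squares of units. Let $g^*_{D,p}(\alpha)$ count those whose form lies in $\mathcal V^*(\mathbb Z_p)$, so that $g^*=g$ for $p\ne3$. Using the Tate pairing, put
$$\hat g(\beta)=|H^0(\mathbb Q_p,M_D)|^{-1}\sum_\alpha g(\alpha)\langle\alpha,\beta\rangle .$$
The local reflection theorem states that, for every $p$,
$$\hat g_{D,p}=g^*_{-27D,p}.\tag{2.1}$$

Let $g_p$ be local functions, equal to the indicator of the unramified classes for almost all $p$. Put
$$\mathcal H_D((g_p))=|H^0(\mathbb Q,M_D)|^{-1}\sum_{\alpha\in H^1(\mathbb Q,M_D)}\prod_pg_p(\alpha).$$
Poisson summation for the Poitou–Tate sequence gives
$$\mathcal H_{-27D}((\hat g_p))=c_D\,\mathcal H_D((g_p)),\qquad c_D=\begin{cases}3,&D>0,\\1,&D<0.\end{cases}\tag{2.2}$$
If $g_p$ counts the local orders of discriminant $D$ with weights $\Phi_p$, then
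$$\mathcal H_D((g_p))=2\sum_{\operatorname{disc}R=D}\frac{\Phi(R)}{|\operatorname{Aut}R|}.$$

**(F6) Real characters** (Jutila [J]). Summing over real primitive characters $\chi$ of conductor in $(1,Q]$,
$$\sum_\chi\Big|\sum_{m\le y}\chi(m)\Big|^2\ll Qy(\log 2Q)^C .$$
Partial summation and Minkowski's inequality then give
$$\sum_\chi|L(s,\chi)|^2\ll\varepsilon^{-2}|s|^2Q(\log2Q)^C\qquad(\Re s\ge\tfrac12+\varepsilon).\tag{2.3}$$

## 3. A self-dual summation formula

In this section $n$ is squarefree and prime to $6$.

**Lemma 4.** Let $E$ be an étale cubic $\mathbb Q_p$-algebra. Let $o_k$ be the number of orders of index $p^k$ in $\mathcal O_E$, and let $\ell_k$ be the sum of $\lambda_p(R)$ over these orders. Then $\ell_k=o_{k+1}-1$ for all $k\ge-1$.

*Proof.* The case $k=-1$ is trivial. For $k\ge0$, count pairs $R'\subset R$ of indices $p^{k+1}$ and $p^k$ in two ways, as in [BST]. By (F1),
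$$\ell_k+o_k=(o_{k+1}-o_{k-1})+(\ell_{k-1}+o_{k-1}).$$
The two brackets count the pairs in which the form of $R'$ is primitive and imprimitive, respectively. Thus $\ell_k-o_{k+1}=\ell_{k-1}-o_k$, and induction finishes the proof. ∎

Put $x=p^{-2s}$ and $\lambda=\lambda_p(\mathcal O_E)$. Let $u=1$ if $E$ is unramified, and $u=0$ otherwise. By (F2) and Lemma 4,
$$\eta_p:=\sum_ko_kx^k=\frac{1+\lambda x+ux^2}{(1-x)(1-px^3)},\qquad
\eta'_p:=\sum_k\ell_kx^k=\frac{\lambda+ux+px^2}{(1-x)(1-px^3)}.\tag{3.1}$$
For $\Re s\ge1$ we have $\eta_p=1+O(p^{-2})$ and $\eta_p'=\lambda+O(p^{-2})$. For $\Re s\ge1/4$ both functions are holomorphic and $O(1)$.

Let $\theta_n(f)=1$ if, modulo every prime dividing $n$, the form $f$ is a scalar multiple (possibly zero) of the cube of a linear form. Otherwise let $\theta_n(f)=0$. Put $J=\left(\begin{smallmatrix}0&1\\3&0\end{smallmatrix}\right)$.

**Proposition 5.** We have
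$$\widehat{\lambda_n}=\theta_n/n,\qquad \xi^*(s,\theta_n)=n^{-2s}J\,\xi(s,\lambda_n).$$
Consequently
$$\xi(1-s,\lambda_n)=n^{2s-1}\,\mathbf M(s)J\,\xi(s,\lambda_n).\tag{3.2}$$

*Proof.* The first identity is [TT2, Prop. 1]. The function $\nu_p$ is the sum of the indicators of the $p+1$ hyperplanes $\{f:f(P)=0\}$, for $P\in\mathbb P^1(\mathbb F_p)$. Their annihilators are the lines spanned by cubes, and these lines meet only at $0$. Hence $\widehat{\nu_p}=\theta_p/p+\mathbf 1_{\{0\}}$. Subtract $\hat1=\mathbf 1_{\{0\}}$ and use the Chinese remainder theorem.

For the second identity, note that a nondegenerate form in $\mathcal V^*$ with $\theta_n=1$ has discriminant $D'=-27n^2D$ for some integer $D\neq0$. Fix $D$. Let $g_p$ count the local orders of discriminant $D$, with weight $\lambda_p$ if $p\mid n$ and weight $1$ otherwise.

If $p\nmid n$, then $g_p=g_{n^2D,p}$. So $\hat g_p=g^*_{D',p}$ by (2.1).

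Suppose $p\mid n$. Since $p\ge5$, every maximal cubic $\mathbb Z_p$-order has discriminant of valuation at most $2$. Lemma 4 therefore applies to every class and gives $g_p=g_{n^2D,p}-1$. The local Euler characteristic formula reads
$$|H^1(\mathbb Q_p,M_D)|=|H^0(\mathbb Q_p,M_D)|\,|H^0(\mathbb Q_p,M_{D'})|.$$
Together with (2.1), it gives
$$\hat g_p=g_{D',p}-|H^0(\mathbb Q_p,M_{D'})|\,\mathbf 1_{\{0\}}.$$

An order of discriminant $D'$ has $\theta_p=0$ exactly when its form has type $(1^21)$. By Hensel's lemma, this means that the order is $\mathbb Z_p\times\mathcal O$, where $\mathcal O$ is the quadratic order of discriminant $D'$. Such orders occur only in the class $0$, and there is one for each factor $\mathbb Q_p$ of that algebra. The number of these factors is $|H^0(\mathbb Q_p,M_{D'})|$. Thus $\hat g_p$ counts the orders of discriminant $D'$ with $\theta_p=1$.

By (2.2), the $\theta_n$-weighted class number of $\mathcal V^*$ at $D'$ is $c_D$ times the $\lambda_n$-weighted class number of $\mathcal V$ at $D$. This is the second identity. Now (3.2) follows from (F3). ∎

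For Theorem 2 we also need local conditions. Let $r$ be squarefree and prime to $n$, and let $\mathcal E=(E_p)_{p\mid r}$ be a collection of local étale cubic algebras. Let $\Phi_{n,\mathcal E}$ be $\lambda_n$ times the indicator that $R\otimes\mathbb Z_p\cong\mathcal O_{E_p}$ for all $p\mid r$. Grouping orders by their algebra gives, for $\Re s>1$,
$$\xi^\pm(s,\Phi_{n,\mathcal E})=\sum_{\substack{\pm D_K>0\\K\otimes\mathbb Q_p\cong E_p\ (p\mid r)}}\frac{|D_K|^{-s}}{|\operatorname{Aut}K|}\prod_{p\mid n}\eta'_p\prod_{p\nmid nr}\eta_p.\tag{3.3}$$
Write $\xi=\xi_{\rm irr}+\xi_{\rm red}$, according to whether or not $K$ is a field.

**Lemma 6.**

(a) The function $\xi(s,\Phi_{n,\mathcal E})$ has polynomial growth in vertical strips. On $\Re s=1/4$ it is $\ll n^{4/5}(r|s|)^C$. Its residue at $5/6$ is $O(n^{-1/3})$.

(b) The function $\xi_{\rm red}(s,\Phi_{n,\mathcal E})$ continues to $\Re s>1/2$, with polynomial growth and no singularity except a possible simple pole at $1$. For $0<\varepsilon\le1/10$ and $\Re s=\frac12+\varepsilon$,
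$$\sum^\flat_{n\le N,\ (n,r)=1}\tau(n)\,|\xi_{\rm red}(s,\Phi_{n,\mathcal E})|\ll N^{1+2\varepsilon}\big(\varepsilon^{-1}r|s|\log2N\big)^C,$$
with an absolute implied constant.

(c) The residue of $\xi^\pm_{\rm irr}(s,\Phi_{n,\mathcal E})$ at $1$ is $\alpha^\pm n^{-1}\prod_{p\mid r}v(E_p)$.

*Proof.* (a) Fix a small $\varepsilon>0$. On $\Re s=1+\varepsilon$, (3.3) is $\ll n^\varepsilon$.

The condition $\mathcal E$ is defined modulo an integer $m\ll r^2$ composed of primes dividing $r$. Hence $|\widehat\Phi_{n,\mathcal E}|\le\theta_n/n$. On $\Re s=-\varepsilon$, (F3) and Proposition 5 give
$$\xi(s,\Phi_{n,\mathcal E})\ll(r|s|)^Cn^{3+4\varepsilon}|\xi^*(1+\varepsilon,\theta_n)|\ll(r|s|)^Cn^{1+3\varepsilon}.$$
The Phragmén–Lindelöf principle gives the first two assertions.

For fixed $a,b,c$, the average over $d$ of the number of zeros $(x:1)$ of $f$ modulo $p$ is $1$. So the average of $\lambda_p$ over $d$ is $\mathbf 1_{p\mid a}$, and
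$$\int\lambda_p\,d\mu_p=p^{-1/3},\qquad\int\lambda_p\,df=p^{-1}.\tag{3.4}$$
This bounds the residue at $5/6$.

(b) Let $\sigma=\Re s\ge\frac12+\varepsilon$. The reducible algebras are indexed by fundamental discriminants $d$, including $d=1$. Each has weight $1/2$, except for $d=1$. Changing that weight to $1/2$ alters (3.3) by a holomorphic function of size $\ll\varepsilon^{-C}C^{\omega(n)}$, which is acceptable.

In (3.1) we have $\lambda=1+\chi_d(p)$ and $u=\chi_d(p)^2$. Each local factor in (3.3) therefore has the form
$$\phi_{p,0}+\phi_{p,1}\chi_d(p)+\phi_{p,2}\chi_d(p)^2,$$
with coefficients independent of $d$. For $p\nmid n$, these coefficients are $1+O(p^{-2\sigma})$, $O(p^{-2\sigma})$ and $O(p^{-2\sigma})$. For $p\mid n$, they are $O(1)$, $O(1)$ and $O(p^{-2\sigma})$.

Write $d=d_0m$, where $d_0\mid8r$ and $m$ is positive, squarefree and prime to $2r$. The conditions on $d$, and the factor at $2$, depend only on $d_0$ and on the values $\psi(m)$ of the real characters $\psi$ modulo $8r$. At a cost of $O(r^C)$, we may thus fix $d_0$ and sum over $m$ with a weight $\psi(m)$.

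Expand the product over $p\nmid2r$. This gives a sum over coprime squarefree $b,c$, prime to $2r$, of terms $\chi_d(b)\chi_d(c)^2$. The coefficients are
$$\ll\varepsilon^{-C}C^{\omega(n)+\omega(bc)}(b,n)^{2\sigma}(bc)^{-2\sigma}.$$

Let $\psi_b$ be the primitive character inducing $\psi(\cdot)\left(\frac\cdot b\right)$. These characters are distinct for distinct $b$ and have conductor at most $8rb$. Only $\psi_1$ can be principal. The sum over $m$ is
$$\prod_{p\nmid2rbc}(1+\psi_b(p)p^{-s}).$$
This equals $L(s,\psi_b)/\zeta(2s)$ times a holomorphic factor of size $O(C^{\omega(2rbc)})$.

After summing over $c$, we are left with the majorant
$$(r/\varepsilon)^CC^{\omega(n)}\sum_bC^{\omega(b)}(b,n)^{2\sigma}b^{-2\sigma}|L(s,\psi_b)|.$$
By (2.3) and Cauchy–Schwarz, away from $s=1$,
$$\sum_bC^{\omega(b)}b^{-2\sigma}|L(s,\psi_b)|\ll(r|s|/\varepsilon)^C.$$
This proves the continuation and the polynomial growth. The stated average follows from
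$$\sum^\flat_{n\le N}C^{\omega(n)}(b,n)^{2\sigma}\ll C^{\omega(b)}N^{2\sigma}(\log2N)^C.$$

(c) By (a) and (b), the pole is at most simple. Its residue is then given by (F4) and (3.4). ∎

Fix a smooth function $U:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Then $\widetilde U$ decays rapidly in vertical strips, and its only singularity is a simple pole at $0$.

Put
$$G(s)=(G_+(s),G_-(s))=(1,1)\,\mathbf M(s)J.$$
This row vector is holomorphic for $\Re s>1/6$, has polynomial growth in vertical strips, and vanishes at $s=1$.

Write $\sum_R^{\rm irr}$ for a sum over isomorphism classes of orders in cubic fields, with weights $1/|\operatorname{Aut}R|$. Define
$$\mathcal N_n(Y)=\sum_R^{\rm irr}\lambda_n(R)\,U(|\operatorname{disc}R|/Y),$$
$$I_n(Y)=\frac1{2\pi i}\int_{(2)}\widetilde U(1-s)Y^{1-s}n^{2s-1}G(s)\,\xi_{\rm irr}(s,\lambda_n)\,ds.$$

**Lemma 7.** For $0<\varepsilon\le1/10$ there are numbers $\rho(n)\ge0$ satisfying
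$$\sum^\flat_{n\le N}\tau(n)\rho(n)\ll N^{1+2\varepsilon}(\varepsilon^{-1}\log2N)^C$$
such that, for all $Y>0$,
$$\mathcal N_n(Y)-I_n(Y)\ll \frac Yn+\frac{Y^{5/6}}{n^{1/3}}+1+\big(Y^{1/2+\varepsilon}+Y^{1/2-\varepsilon}n^{2\varepsilon}\big)\rho(n).$$

*Proof.* By Mellin inversion,
$$\mathcal N_n(Y)=\frac1{2\pi i}\int_{(2)}\widetilde U(s)Y^s\,(1,1)(\xi-\xi_{\rm red})(s,\lambda_n)\,ds.$$
Move the $\xi$-part to $\Re s=\frac12-\varepsilon$ and the $\xi_{\rm red}$-part to $\Re s=\frac12+\varepsilon$. By Lemma 6, the residues total $O(Y/n+Y^{5/6}n^{-1/3})$. By (3.2), the $\xi$-integral equals
$$\frac1{2\pi i}\int_{(1/2+\varepsilon)}\widetilde U(1-s)Y^{1-s}n^{2s-1}G(s)(\xi_{\rm irr}+\xi_{\rm red})(s,\lambda_n)\,ds.$$

The two integrals involving $\xi_{\rm red}$ give the last error term, with
$$\rho(n)=\int_{(1/2+\varepsilon)}\big(|\widetilde U(s)|+|\widetilde U(1-s)G(s)|\big)\,|\xi_{\rm red}(s,\lambda_n)|\,|ds|.$$
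Lemma 6(b) bounds the average of $\rho$.

Move the remaining integral to $\Re s=2$. There is no pole at $5/6$, since $G\xi$ is holomorphic there by (3.2), and so is $G\xi_{\rm red}$. At $s=1$, the product $G\xi_{\rm irr}$ is holomorphic and is $O(1/n)$, by Lemma 6(c). The pole of $\widetilde U(1-s)$ therefore contributes $O(1)$. ∎

## 4. Proof of Theorem 1

Write $\mathcal M(X,t)$ for the sum in Theorem 1, and put $\Lambda=(2+|t|)\log X$. Let $A\ge2$, to be chosen later, and let $Z\ge1$. Let $B\ge1$ be the least number such that
$$\mathcal M(X,t)\le B\,X(1+X/Z)\Lambda^A\qquad\text{for all }X\ge3,\ t\in\mathbb R.\tag{4.1}$$
It is finite, because convexity gives $\mathcal M(X,t)\ll X^2(2+|t|)^2$. We shall bound $B$ independently of $Z$.

In this section, implied constants may depend on $A$, but not on $B$ or $Z$. **The exponents $C$ do not depend on $A$.**

Apply Cauchy's formula to $L_K(z)^2e^{(z-w)^2}/(z-w)$ in the strip $\frac12\le\Re z\le2$. For a field $K$ and $\Re w\ge\frac12+\varepsilon$, this gives
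$$|L_K(w)|^2\ll1+\varepsilon^{-1}\int_{\mathbb R}|L_K(\tfrac12+i\Im w+iv)|^2e^{-v^2}dv.\tag{4.2}$$
(For $\Re w\ge3/2$ the inequality is trivial.)

**Proposition 8.** Let $V$ range over a family of smooth real functions supported in $[1/2,2]$, with each derivative uniformly bounded. Put
$$S_R(N,t)=\sum^\flat_n\lambda_n(R)n^{-1/2-it}V(n/N).$$
For $Y\ge X\ge3$ and $N\ge1/2$, and with $\Delta=1+N^2/X$,
$$\sum^{\rm irr}_R|S_R(N,t)|^2\,U\Big(\frac{|\operatorname{disc}R|}Y\Big)\ll(\Delta\log X)^C\Big(\frac{Y^2}X+BX(1+X/Z)\Lambda^A\Big).$$
The exponent $C$ does not depend on the family of functions $V$.

*Proof.* Take $\varepsilon=1/(10\log X)$, and put $a(n)=n^{-1/2-it}V(n/N)$. Note that
$$N^\varepsilon\ll\Delta,\qquad\log(2+N)\ll\Delta\log X,\qquad Y^\varepsilon\ll Y/X.$$

**Step 1: a majorant without squares.** Let $f$ be the form of $R$, and write $\lambda=\lambda_p(R)$. Then $\lambda^2\le4+p^2\mathbf 1_{p\mid f}$. Hence, as Hermitian forms,
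$$0\le\begin{pmatrix}1&\lambda\\\lambda&\lambda^2\end{pmatrix}\le\begin{pmatrix}1&\lambda\\\lambda&4+p^2\mathbf 1_{p\mid f}\end{pmatrix}.$$
Such inequalities are preserved by tensor products. Take the product over $5\le p\le2N$ and evaluate at the vector $a$. Writing $g=(n_1,n_2)$ and $n=n_1n_2/g^2$, we obtain
$$|S_R|^2\le\sum^\flat_{n_1,n_2}a(n_1)\overline{a(n_2)}\,\lambda_n(R)\prod_{p\mid g}(4+p^2\mathbf 1_{p\mid f}).$$

For $e\mid g$, the map $f\mapsto ef$ multiplies the discriminant by $e^4$. It preserves $\lambda_n$, irreducibility and stabilizers. The left side of the proposition is therefore at most
$$\sum^\flat_{n_1,n_2}a(n_1)\overline{a(n_2)}\sum_{e\mid g}4^{\omega(g/e)}e^2\,\mathcal N_n(Y/e^4).\tag{4.3}$$
We now apply Lemma 7.

**Step 2: the error terms.** We have $g^2n\le4N^2$. Each pair $(g,n)$ comes from at most $\tau(n)$ pairs $(n_1,n_2)$. So the error terms contribute
$$\ll\sum^\flat_{g^2n\le4N^2}\frac{5^{\omega(g)}\tau(n)}{g\sqrt n}\Big(\frac Yn+\frac{Y^{5/6}}{n^{1/3}}+g^2+Y^{1/2+\varepsilon}(2N)^{4\varepsilon}\rho(n)\Big).$$
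This is
$$\ll(\Delta\log X)^C\big(Y+Y^{5/6}N^{1/3}+N^2+Y^{1/2+\varepsilon}N\big).$$
Since $N^2\le\Delta Y$, it is $\ll(\Delta\log X)^CY^2/X$.

**Step 3: the dual terms.** By (3.3), the terms $I_n$ contribute
$$\sum_{K\text{ field}}\frac1{|\operatorname{Aut}K|}\,\frac1{2\pi i}\int_{(\sigma)}\widetilde U(1-s)G_{\operatorname{sgn}D_K}(s)\,Y^{1-s}|D_K|^{-s}\,T_K(s)\,ds\tag{4.4}$$
to (4.3), where
$$T_K(s)=\sum^\flat_{n_1,n_2}a(n_1)\overline{a(n_2)}\,n^{2s-1}\prod_{p\mid g}(4+p^{4s-2})\prod_{p\mid n}\eta_p'\prod_{p\nmid n}\eta_p .$$
Each integrand is holomorphic for $\Re s>1$, so we may choose $\sigma$ separately for each $K$. Take $\sigma=1+\varepsilon$ if $|D_K|\le X$, and $\sigma=3$ otherwise.

Mellin inversion gives, on lines far to the right,
$$T_K(s)=\frac1{(2\pi i)^2}\iint\widetilde V(z_1)\widetilde V(z_2)N^{z_1+z_2}\,\Pi_K\,dz_1\,dz_2.$$
Here, with $w_1=\frac32+it+z_1-2s$ and $w_2=\frac32-it+z_2-2s$,
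$$\Pi_K=\eta_2\eta_3\prod_{p\ge5}\Big[\eta_p\Big(1+\frac{1+4p^{2-4s}}{p^{w_1+w_2}}\Big)+\eta'_p\,(p^{-w_1}+p^{-w_2})\Big].$$

For $\Re w_j\ge\frac12+\varepsilon$, the factor at $p\ge5$ is
$$1+\lambda_K(p)(p^{-w_1}+p^{-w_2})+O(p^{-1-2\varepsilon}).$$
In this region, $\Pi_K$ is therefore $L_K(w_1)L_K(w_2)$ times a holomorphic function of size $O(\varepsilon^{-C})$.

Since $L_K$ is entire, we may move to $\Re z_j=2\sigma-1+\varepsilon$, where $\Re w_j=\frac12+\varepsilon$. Using $Y\ge X$,
$$N^{4\sigma-2+2\varepsilon}Y^{1-\sigma}|D_K|^{-\sigma}\ll\Delta^C\Big(\frac X{|D_K|}\Big)^\sigma\ll\Delta^C\min\Big\{\frac X{|D_K|},\frac{X^3}{|D_K|^3}\Big\}.$$

For $\Re w=\frac12+\varepsilon$, use (4.2), split $|D_K|$ into dyadic ranges, and apply (4.1). This gives
$$\sum_K\min\Big\{\frac X{|D_K|},\frac{X^3}{|D_K|^3}\Big\}|L_K(w)|^2\ll(\log X)^2BX(1+X/Z)\big((2+|\Im w|)\log X\big)^A.$$

Finally, use $2|L_K(w_1)L_K(w_2)|\le|L_K(w_1)|^2+|L_K(w_2)|^2$ and
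$$2+|\Im w_j|\ll(2+|t|)(1+|z_j|)|s|.$$
The integrals converge by the rapid decay of $\widetilde U$ and $\widetilde V$. The pole of $\widetilde U$ costs at most $\varepsilon^{-1}$. Hence (4.4) is $\ll(\Delta\log X)^CBX(1+X/Z)\Lambda^A$. ∎

The term involving $B$ in Proposition 8 does not grow with $Y$. We exploit this next.

**Proposition 9.** For every prime $p\ge5$, uniformly in $p$,
$$\mathcal M(X,t)\ll\Lambda^C\big(p^{11}X+p^{-1}BX(1+X/Z)\Lambda^A\big).$$

*Proof.* **Step 1: inflation.** Let $f_0$ be the form of $\mathcal O_K$. It is nonzero modulo $p$. The ring $\mathbb Z+p\mathcal O_K$ has form $pf_0$, so it has one subring $R$ of index $p$ for each point of $\mathbb P^1(\mathbb F_p)$.

At least $p-2$ of these points are not zeros of $f_0$. Move such a point to $(1:0)$. The form of $R$ is then $f_0(x,py)$, which is congruent modulo $p$ to a nonzero multiple of $x^3$. Thus $\lambda_p(R)=0$. Moreover $\operatorname{disc}R=p^6D_K$, and $R$ is maximal away from $p$. For each of these orders, $S_R(N,t)$ therefore equals
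$$S_{K,p}(N,t):=\sum^\flat_{p\nmid n}\lambda_K(n)n^{-1/2-it}V(n/N).$$

In $\sum^{\rm irr}_R$, each suborder of $\mathcal O_K$ is counted with weight $1/|\operatorname{Aut}K|\ge1/3$. Proposition 8 with $Y=p^6X$ gives
$$\sum_{K\in\mathcal F(X)}|S_{K,p}(N,t)|^2\ll(\Delta\log X)^{C_1}\big(p^{11}X+p^{-1}BX(1+X/Z)\Lambda^A\big)\tag{4.5}$$
for an absolute constant $C_1$.

**Step 2: restoring all coefficients.** Write
$$L_K(w)=\Big(\sum_dh_K(d)d^{-w}\Big)\prod_{q\nmid6p}\big(1+\lambda_K(q)q^{-w}\big),$$
where $q$ runs over primes. For $q\mid6p$ we have $|h_K(q^k)|\le k+1$. For $q\nmid6p$ we have $h_K(q)=0$ and $|h_K(q^k)|\le4\cdot2^k$.

Since $2<\sqrt5$, it follows that $|h_K|$ has a multiplicative majorant $h$, independent of $K$, with
$$\sum_{d\le2N}h(d)d^{-1/2}\ll(\log4N)^C$$
uniformly in $p$. Moreover,
$$\Big|\sum_n\lambda_K(n)n^{-1/2-it}V(n/N)\Big|\le\sum_{d\le2N}\frac{h(d)}{\sqrt d}\,|S_{K,p}(N/d,t)|.\tag{4.6}$$

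**Step 3: the approximate functional equation.** By [IK, Thm. 5.3], for any $c>0$,
$$|L_K(\tfrac12+it)|\le2\,\bigg|\sum_n\frac{\lambda_K(n)}{n^{1/2+it}}\,\frac1{2\pi i}\int_{(c)}\Big(\frac{\sqrt{|D_K|}}n\Big)^ze^{z^2}\frac{\gamma(\frac12+it+z)}{\gamma(\frac12+it)}\frac{dz}z\bigg|.$$
Insert a smooth partition of unity $\sum_NV_0(n/N)$, with $N=1,2,4,\dots$ and $V_0$ supported in $[1/2,2]$. Take $c=1/\log X$ when $N\le\sqrt X$, and $c=C_1+1$ otherwise. Put $V_N(y)=y^{-c}V_0(y)$. These functions form a family as in Proposition 8.

By Stirling's formula, for $K\in\mathcal F(X)$,
$$L_K(\tfrac12+it)\ll\Lambda^C\sum_N\Big(1+\frac{N^2}X\Big)^{-\frac{C_1+1}2}\int_{\mathbb R}\Big|\sum_n\frac{\lambda_K(n)V_N(n/N)}{n^{1/2+i(t+v)}}\Big|\,e^{-|v|}\,dv.$$
Take $\ell^2$-norms over $K$, and apply Minkowski's inequality, (4.6) and (4.5). The remaining sum over $N$ is
$$\sum_N(1+N^2/X)^{-1/2}(\log4N)^C\ll(\log X)^{C+1}.$$
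The proposition follows. ∎

*Proof of Theorem 1.* Let $C_0\ge1$ be an admissible exponent in Proposition 9, and set $A=12C_0$. Let $\kappa\ge3$ be an admissible implied constant for this $A$.

Given $X$ and $t$, choose a prime $p$ between $2\kappa\Lambda^{C_0}$ and $4\kappa\Lambda^{C_0}$. Then
$$\mathcal M(X,t)\le\big(4^{11}\kappa^{12}+B/2\big)\,X(1+X/Z)\Lambda^A .$$
Since $B$ is finite and minimal, $B\le2\cdot4^{11}\kappa^{12}$. This bound does not depend on $Z$. Let $Z\to\infty$ in (4.1). ∎

## 5. Proof of Theorem 2 and Corollary 3

It suffices to treat each sign $\pm$ of the discriminant separately. Let $\mathcal S$ be a finite set of primes containing $2$, $3$ and every prime at which $\Sigma$ imposes a condition. In this section $\varepsilon>0$ is small and fixed, and implied constants may depend on $\varepsilon$ and $\Sigma$.

Let $W$ be smooth and supported in $[1,2]$. Let $\|W\|$ be its $C^k$-norm, for a sufficiently large absolute constant $k$. We first prove that, for some absolute $\delta_0>0$,
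$$\sum_{K\in\mathcal F_\Sigma}\frac{L_K(\frac12)}{|\operatorname{Aut}K|}W\Big(\frac{|D_K|}X\Big)=\int_0^\infty W\Big(\frac yX\Big)(c_\Sigma\log y+c_\Sigma'')\,dy+O(\|W\|X^{1-\delta_0}).\tag{5.1}$$

Put $H(z)=e^{z^2}\gamma(\frac12+z)/\gamma(\frac12)$ and
$$F(s,w)=\sum_{K\in\mathcal F_\Sigma}\frac{L_K(w)\,|D_K|^{-s}}{|\operatorname{Aut}K|}.$$
By Theorem 1, (4.2) and Cauchy–Schwarz, this series converges absolutely for $\Re s>1$ and $\Re w>1/2$, with polynomial growth in $w$. By the functional equation of $L_K$, the left side of (5.1) equals
$$\frac2{(2\pi i)^2}\int_{(1+2\varepsilon)}\int_{(\varepsilon)}F(s,\tfrac12+z)\,\widetilde W(s+\tfrac z2)\,X^{s+z/2}H(z)\,\frac{dz}z\,ds.\tag{5.2}$$
From now on, $w=\frac12+z$.

**Step 1: a sieve on Euler factors.** Let $L_p(w)$ be the Euler factor of $L_K$ at $p$. For $p\notin\mathcal S$, put
$$P_p=\eta_p\,(1+p^{-2w})+\eta_p'\,(p^{-w}+p^{-2w}),\qquad Q_p=L_p(w)-P_p.$$
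For $p\in\mathcal S$, put $Q_p=L_p(w)\mathbf 1_{\Sigma_p}$. These quantities depend only on $K\otimes\mathbb Q_p$, $s$ and $w$.

At unramified primes, $\lambda_K(p^2)=1+\lambda_K(p)$. Hence, for $\Re s\ge1$ and $\Re w\ge1/2$,
$$Q_p\ll p^{-3/2}+p^{-1}\mathbf 1_{p\mid D_K}.\tag{5.3}$$

Let $r$ run over the squarefree multiples of $\prod_{p\in\mathcal S}p$. Then $F=\sum_rF_r$, where
$$F_r(s,w)=\sum_{\substack{K\text{ field}\\\pm D_K>0}}\frac{|D_K|^{-s}}{|\operatorname{Aut}K|}\prod_{p\mid r}Q_p\prod_{p\nmid r}P_p .$$
The last product is continued to $\Re w>1/2$ as
$$L_K(w)\prod_{p\mid r}L_p^{-1}\prod_{p\nmid r}(1-Q_p/L_p).$$

By (5.3), for any $r_0\ge1$,
$$\sum_{r>r_0}\Big|\prod_{p\mid r}Q_p\prod_{p\nmid r}P_p\Big|\ll\frac{|L_K(w)|}{r_0^{1/3}}\prod_p\big(1+Cp^{1/3}|Q_p|\big)\ll\frac{|D_K|^\varepsilon|L_K(w)|}{r_0^{1/3}}.$$
By Theorem 1, the terms with $r>r_0$ therefore contribute $O(\|W\|X^{1+3\varepsilon}r_0^{-1/3})$ to (5.2).

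**Step 2: small $r$.** For $r\le r_0$, move to $\Re z=4/3$. By (3.3),
$$F_r(s,w)=\sum_{\mathcal E}Q_{\mathcal E}(s,w)\sum^\flat_{(n,r)=1}b(n,w)\,\xi^\pm_{\rm irr}(s,\Phi_{n,\mathcal E}).$$
Here $\mathcal E$ runs over the $O(C^{\omega(r)})$ collections of local algebras at the primes dividing $r$. The factor $Q_{\mathcal E}=\prod_{p\mid r}Q_p$ is holomorphic and $O(C^{\omega(r)})$ for $\Re s\ge1/4$ and $\Re w\ge1/2$. The coefficients satisfy
$$b(n,w)=\prod_{p\mid n}(p^{-w}+p^{-2w})\prod_{p\nmid nr}(1+p^{-2w})\ll\tau(n)\,n^{-\Re w}\qquad(\Re w\ge\tfrac12+\varepsilon).$$

Write $\xi_{\rm irr}=\xi-\xi_{\rm red}$. For each $n$, move the $\xi$-part to $\Re s=1/4$ and the $\xi_{\rm red}$-part to $\Re s=11/20$. Apart from the residue at $s=1$, three terms result. For each of them, place $z$ on the line shown in the table. Lemma 6 shows that the sum over $n$ converges absolutely there.

| Term | $\Re s$ | $\Re z$ | Exponent of $X$ |
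|---|---|---|---|
| Integral of $\xi$ | $1/4$ | $4/3$ | $11/12$ |
| Integral of $\xi_{\rm red}$ | $11/20$ | $2/3$ | $53/60$ |
| Residue at $5/6$ | $5/6$ | $1/5$ | $14/15$ |

Summed over $r\le r_0$, these terms are $O(\|W\|r_0^CX^{14/15})$.

**Step 3: the main term.** By Lemma 6(c), the residues at $s=1$ sum to
$$\alpha^\pm\prod_{p\mid r}q_p(w)\prod_{p\nmid r}\pi_p(w),$$
where
$$q_p(w)=\sum_Ev(E)\,Q_p(E;1,w),\qquad\pi_p(w)=1+p^{-2w}+p^{-1}(p^{-w}+p^{-2w}).$$
This expression is holomorphic for $\Re w>1/2$, so we may move back to $\Re z=\varepsilon$. By (5.3) and (F4), $q_p\ll p^{-3/2}$. Extending the sum to all $r$ thus costs $O(\|W\|X^{1+\varepsilon}r_0^{-1/3})$.

At $s=1$, substituting the masses of (F4) into (3.1) gives
$$\sum_Ev(E)\eta_p=1,\qquad\sum_Ev(E)\eta'_p=1/p.$$
Hence $\pi_p=\sum_Ev(E)P_p$ for $p\notin\mathcal S$. The complete sum over $r$ is therefore $\alpha^\pm\prod_pt_p(w)$, where
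$$t_p(w)=\sum_{E\in\Sigma_p}v(E)\,L_E(w)$$
and $L_E$ is the Euler factor attached to $E$.

For $p\notin\mathcal S$,
$$t_p(w)=(1-p^{-1})(1-p^{-2})\Big[\frac1{(1-p^{-2w})(1-p^{-3w})}+\frac{p^{-1}}{1-p^{-w}}+p^{-2}\Big].$$
So $\prod_pt_p(w)$ is $\zeta(2w)$ times a function that is holomorphic and bounded for $\Re w\ge11/30$.

Move to $\Re z=-2/15$. The new integral is $O(\|W\|X^{14/15})$. The double pole at $z=0$ gives the main term of (5.1), with
$$c_\Sigma=\frac{\alpha^\pm}2\prod_p\Big(1-\frac1p\Big)t_p(\tfrac12).\tag{5.4}$$
The product converges absolutely and each factor is positive, so $c_\Sigma>0$. If $\Sigma$ allows both signs, the two constants are added.

The total error is
$$\ll\|W\|\big(X^{1+3\varepsilon}r_0^{-1/3}+r_0^CX^{14/15}\big).$$
Take $r_0$ to be a small fixed power of $X$, and then take $\varepsilon$ small. This proves (5.1).

**Step 4: removing the weights.** Let $0<\beta\le1/6$. Choose $0\le W\le1$, equal to $1$ on $[1+X^{-\beta},\,2-X^{-\beta}]$, with $\|W\|\ll X^{k\beta}$.

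Among the fields with $X<|D_K|\le2X$, only $O(X^{1-\beta})$ are cyclic or have $W(|D_K|/X)\ne1$. By Cauchy–Schwarz and Theorem 1, the sum of $|L_K(1/2)|$ over these fields is $O(X^{1-\beta/2+\varepsilon})$. Take $\beta$ small enough that $k\beta\le\delta_0/2$, and sum over dyadic ranges. This proves Theorem 2. ∎

*Proof of Corollary 3.* The values $L_K(1/2)$ are real. Let $N_+$ be the number of $K\in\mathcal F_\Sigma(X)$ with $L_K(1/2)>0$. For large $X$, Theorems 1 and 2 and Cauchy–Schwarz give
$$X\log X\ll_\Sigma\sum_{\substack{K\in\mathcal F_\Sigma(X)\\L_K(1/2)>0}}L_K(\tfrac12)\ll N_+^{1/2}\big(X(\log X)^A\big)^{1/2}.$$
Hence $N_+\gg_\Sigma X/(\log X)^{A-2}$. Since $\zeta(1/2)<0$, these fields have $\zeta_K(1/2)<0$. Only $O(X^{1/2})$ of them are cyclic. ∎
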